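\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\rno}{\mathbb{R}^{n+1}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\title[Long time behavior of non-compact Gauss curvature flows]{The long time behavior of complete non-compact graphs\\ evolving by powers of Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

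\begin{document}
\maketitle

\section{Introduction}

We study the shape, as $t\to+\infty$, of complete non-compact convex hypersurfaces $\Sigma_t=F(M^n,t)\subset\rno$ moving by the \emph{$\alpha$-Gauss curvature flow}
\begin{equation}\label{flow}
\frac{\bd}{\bd t}F=K^\alpha\,\vec n. \tag{$*^\alpha$}
\end{equation}
Here $\alpha>0$, $K$ is the Gauss curvature and $\vec n$ is the inner unit normal.

For closed hypersurfaces the flow goes back to W.~Firey \cite{F}. They shrink to a point \cite{T1,Ch85}, and for $\alpha>\frac1{n+2}$ they become round, by the work of Andrews \cite{A99}, Guan and Ni \cite{GN}, Andrews, Guan and Ni \cite{AGN}, and Brendle, Choi and Daskalopoulos \cite{BCD}.

In the non-compact case, K.~Choi, P.~Daskalopoulos, L.~Kim and K.~Lee \cite{CDKL} proved that every complete locally uniformly convex graph has a smooth evolution for all time. They asked whether the translating solitons of J.~Urbas \cite{U} arise as its limits. For $\alpha>\frac12$ there is one such soliton over each bounded convex domain. For $\alpha\le\frac12$ there is a rotationally symmetric entire one for each speed, and H.~Jian and X.-J.~Wang \cite{JW} found others for $\alpha<\frac12$. B.~Choi, K.~Choi and Daskalopoulos \cite{CCD} proved convergence for graphs over \emph{bounded} domains when $\alpha\ge1$, and under a further hypothesis when $\frac12<\alpha<1$. For $n\ge2$ we know of no earlier theorem on the convergence of entire graphs to translators. In this work we answer the question of \cite{CDKL} for graphs over arbitrary domains, with no symmetry and no restriction on the rate of growth.

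\smallskip

Let $\Sigma_0$ bound an unbounded closed convex set $\hS_0$ which has interior points and contains no line. After a rigid motion, $\hS_0$ is the epigraph of a convex function $u_0:\rn\to[0,+\infty]$ with $u_0(0)=0$ and compact level sets $\Omega_z=\{u_0\le z\}$. We define $\Sigma_t=\bd\hS_t$, where $\hS_t$ is the closure of the union of the bodies bounded at time $t$ by the smooth closed strictly convex solutions which start in the interior of $\hS_0$. Every smooth complete strictly convex solution, such as that of \cite{CDKL}, coincides with $\Sigma_t$ (Proposition \ref{prop:unique}).

Let $\cC$ be the asymptotic cone of $\hS_0$. Denote by $X(t)$ a lowest point of $\Sigma_t$, the \emph{tip}, and by $H(t)$ its height. We say that $\Sigma_0$ has \emph{bounded eccentricity} if
\begin{equation}\label{ecc}
(\diam\Omega_z)^n\le\Lambda_0\,|\Omega_z|\qquad\text{for some $\Lambda_0$ and all }z\ge1 .
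\end{equation}
In this case $\cC$ either has interior points or is a ray. If it is a ray, then $H$ is differentiable for large $t$ by Theorem \ref{thm:speed} below, and we normalize the speed of the tip by setting
\[
\widetilde\Sigma_t=H'(t)^{\frac1{n\alpha}}\,\big(\Sigma_t-X(t)\big).
\]

\begin{theorem}\label{thm:main}
Let $\alpha>\frac1{n+2}$ and let $\Sigma_0$ have bounded eccentricity. As $t\to+\infty$, the following hold.
\begin{enumerate}
\item[(i)] If $\cC$ has interior points, then $t^{-\frac1{1+n\alpha}}\Sigma_t$ converges to the self-expander which evolves from $\bd\cC$.
\item[(ii)] If $\cC$ is a ray and $\alpha\le\frac12$, then $\widetilde\Sigma_t$ converges to the rotationally symmetric translator of unit speed.
\item[(iii)] If $\cC$ is a ray and $\alpha>\frac12$, then $\widetilde\Sigma_t$ is asymptotic to the translator over the cross section of $\hS_0$ at the height of the tip. More precisely, the bodies $H'(t)^{\frac1{n\alpha}}\Omega_{H(t)}$ are precompact among convex bodies modulo translations. If they converge to $\Omega$ along a sequence $t_k\to+\infty$, then $\widetilde\Sigma_{t_k}$ converges to the translator over $\Omega$.
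\end{enumerate}
\end{theorem}

Convergence means that the convex sets converge locally in the Hausdorff sense and that their Legendre transforms converge in $C^\infty_{\rm loc}$ in the interior of their domain. In particular the graphs converge in $C^\infty_{\rm loc}(\rn)$ in (ii), and in $C^\infty_{\rm loc}(\operatorname{int}\Omega)$ in (iii). Part (i) is elementary and completes the picture. Part (ii) is a non-compact counterpart of the convergence to round points: the tip forgets the shape of the initial data at infinity.

The proof rests on the fact that the tip \emph{always} translates in the limit, for every power and with no assumption on the level sets. To state this, let
\[
v(y,t)=\sup\{x\cdot y-z:(x,z)\in\hS_t\},\qquad w=-\bd_tv,
\]
with the left derivative where the solution is not smooth. On a smooth solution, $w(y,t)$ is the vertical speed $K^\alpha/\langle\vec n,\vec e_{n+1}\rangle$ at the point of slope $y$. Thus vertical translators are the solutions with constant $w$. We also set
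\[
\gamma=n+2-\tfrac1\alpha,\qquad f(y)=(1+|y|^2)^{-\gamma/2},\qquad d\mu=f\,dy,\qquad A_z=z\,(\Omega_z-\Omega_z)^\circ,
\]
where $\circ$ denotes the polar body.

\begin{theorem}\label{thm:speed}
Let $\alpha>0$ and let $\cC$ be a ray. Write $H=H(t)$ and $d=\diam\Omega_{H(t)}$. Then $H\to+\infty$ and $d/H\to0$. For large $t$ the function $H$ is of class $C^1$, and the following hold with $C$ and $\beta\in(0,1)$ depending only on $n$ and $\alpha$.
\begin{enumerate}
\item[(a)] $\displaystyle\Big|\frac{w(y,t)}{H'(t)}-1\Big|\le C\Big(\frac{d\,|y|}{H}\Big)^\beta$ for $\displaystyle |y|\le\frac H{Cd}$.
\smallskip
\item[(b)] The quantities $H'(t)$, $H/t$ and $\big(\mu(A_H)/|\Omega_H|\big)^\alpha$ agree up to a factor $C$.
\smallskip
\item[(c)] As $t\to+\infty$,
\[
H'(t)^{\frac1\alpha}\,|\Omega_H|=(1+o(1))\cdot
\begin{cases}\mu(\rn)&\text{if }\alpha>\frac12,\\ |\sph^{n-1}|\log(H/d)&\text{if }\alpha=\frac12.\end{cases}
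\]
\end{enumerate}
\end{theorem}

At the growth rate of the entire translator no rescaling is needed, whatever the shape of the level sets at infinity.

\begin{corollary}\label{cor:main}
Let $\bar u:\rn\to\R$ be convex, positive away from the origin, and positively homogeneous of degree $q$. Assume that, as $|x|\to+\infty$, one of the following holds:
\begin{enumerate}
\item[(i)] $\frac1{n+2}<\alpha<\frac12$, $\;q=\frac{1+(n-2)\alpha}{1-2\alpha}$, and $u_0/\bar u\to1$;
\item[(ii)] $\alpha=\frac12$, $\;q=n$, and $(\log u_0)/\bar u\to1$.
\end{enumerate}
Then $\Sigma_t-X(t)$ converges locally smoothly to a rotationally symmetric translator, whose speed depends only on $\bar u$.
\end{corollary}

In particular each of these translators attracts all convex graphs with the same leading behavior at infinity.

\begin{remark}[On the assumptions]
The solitons of Urbas have a ray as their asymptotic cone, and $\cC$ is contained in the asymptotic cone of every rescaled limit of $\Sigma_t$. So they can be limits only if $\cC$ is a ray. Theorem \ref{thm:main}(ii) fails for $\alpha=\frac1{n+2}$, where every paraboloid translates; see \cite{CCK} for smaller powers. The non-symmetric translators of \cite{JW} show that (ii) needs some condition on the level sets. We do not identify the limit shapes when $\alpha\le\frac1{n+2}$ or when \eqref{ecc} fails, although Theorem \ref{thm:speed} still applies if $\cC$ is a ray.
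\end{remark}

\noindent\emph{Discussion of the proof.} The speed $w$ solves a linearized parabolic Monge--Amp\`ere equation, and Theorem \ref{thm:speed}(a) is a scale invariant H\"older estimate for it. The Harnack inequalities of Caffarelli and Guti\'errez \cite{CG} and Huang \cite{H} need a doubling measure. When $\gamma\ge1$ the measure $\mu$ is not doubling on convex sets, and its affine rescalings can concentrate on subspaces. We use only that it is doubling for dilations about $y=0$.

We first show that the tip never resembles a wedge. This is a quantitative version of Caffarelli's localization argument \cite{C1}, and as in \cite{DS12} it uses that the solution has separated from its initial data. We then combine the Krylov--Tso contact set argument \cite{T2} and Moser's logarithmic estimate \cite{M} with a Poincar\'e inequality in the variable $x=Dv$, in which the Monge--Amp\`ere measure is Lebesgue measure.

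To identify the limit for $\alpha\le\frac12$ we adapt the monotonicity formula which Collins and Tong \cite{CT} discovered for optimal transport between homogeneous densities. Our density $f$ is not homogeneous, but for $\alpha>\frac1{n+2}$ a concavity property yields an exact comparison with the rotationally symmetric translator. This carries \eqref{ecc} from the scale $H$ down to the tip. It also reduces the classification of translators of bounded eccentricity to that of closed shrinkers in one dimension less \cite{A03,BCD}. A related radial behavior was found in the plane by Daskalopoulos and Savin \cite{DS09}, for the equation $\det D^2v=|y|^{-\gamma}$.

\smallskip

The \emph{outline} of the paper is the following. Section \ref{sec:prelim} contains the basic equations and barriers. Section \ref{sec:width} excludes wedges, and section \ref{sec:speed} proves Theorem \ref{thm:speed}. Section \ref{sec:mono} treats the monotonicity formula. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in section \ref{sec:long}.

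\subsection{Notation}
\begin{enumerate}
\item Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$ and $\alpha$, and $C_n$ depends only on $n$. We write $a\approx b$ if $cb\le a\le Cb$.
\item $B_r\subset\rn$ is the ball of radius $r$ about the origin, and $\omega_n=|B_1|$.
\item For a convex body $E$, we denote by $h_E$ its support function and by $dS_E$ its surface area measure. Its \emph{width} is $\wid_E(y)=h_E(y)+h_E(-y)$. Thus $A_z=\{\wid_{\Omega_z}\le z\}$. If $E$ has its centroid at the origin, then $\wid_E\le(n+1)h_E$.
\item $|y|_P=\inf\{r>0:y\in rP\}$ is the gauge of a convex body $P\ni0$. Symmetric bodies are symmetric about the origin.
\item $U=\{y:x\cdot y<z\text{ for all }(x,z)\in\cC\setminus\{0\}\}$. This set is open and convex, and $v(\cdot,0)$ is finite on it. It equals $\rn$ if $\cC$ is a ray, and it is bounded if $\vec e_{n+1}$ is an interior point of $\cC$. When $\cC$ has interior points, we choose the vertical direction to be one of them.
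\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

All our estimates are proved on closed approximations, as in \cite{CDKL}. Choose smooth closed strictly convex hypersurfaces $\Gamma^j_0$ in the interior of $\hS_0$, symmetric about $\{z=j\}$, such that every compact subset of the interior of $\hS_0$ is enclosed by $\Gamma_0^j$ for large $j$. Let $\Gamma^j_t$ be their evolutions. Their life spans tend to infinity, by Lemma \ref{lem:barrier} below. The part of $\Gamma^j_t$ in $\{z<j\}$ is the graph of a smooth function $u^j$. Its Legendre transform $v^j$ is smooth on $\rn$, and $x=Dv^j(y)$ is the inverse of $y=Du^j(x)$. We omit the index $j$ when no confusion can arise. Equation \eqref{flow} reads
\begin{equation}\label{dual}
w=-v_t=\Big(\frac f{\det D^2v}\Big)^\alpha,\qquad\text{that is,}\qquad dx=w^{-1/\alpha}\,d\mu(y).
\end{equation}
Chow's Harnack inequality \cite{Ch91} states that, on closed solutions, $t^{\frac{n\alpha}{1+n\alpha}}w(y,t)$ is nondecreasing in $t$. Equivalently, $v$ is concave in $\tau=t^{\frac1{1+n\alpha}}$. In particular
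\begin{equation}\label{harnack}
\frac{v(y,0)-v(y,t)}{(1+n\alpha)\,t}\le w(y,t)\le\frac{2\,\big(v(y,t)-v(y,2t)\big)}{t}.
\end{equation}
By the comparison principle, $v^j$ converges pointwise to the function $v$ of $\Sigma_t$. The latter is convex in $y$, and it is nonincreasing, concave and lower semicontinuous in $\tau$. So it is continuous on $U\times[0,\infty)$, and the convergence is locally uniform there.

We use two theorems of Caffarelli \cite{C1,C2} on Alexandrov solutions whose determinant lies locally between positive constants. First, the contact set with a supporting plane is a single point or has no extreme point inside the domain. Second, strictly convex solutions with $C^\beta$ determinant satisfy interior $C^{2,\beta}$ estimates. Consequently, entire convex solutions of $\det D^2v=f$ are smooth, and so is a convex body whose surface area measure has a smooth positive density.

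\smallskip

Let $P$ be a symmetric convex body and $N\ge1$. Then
\begin{equation}\label{doubling}
\mu(NP)\le N^{n+|\gamma|}\mu(P).
\end{equation}
If $B_1\subset P$, then $f\approx|y|^{-\gamma}$ outside $P$, so that $\mu(2NP\setminus NP)\le CN^{\frac1\alpha-2}\mu(2P\setminus P)$. Summing over dyadic $N$ we obtain in this case, with $\varsigma=\min\{2\alpha,\frac12\}$,
\begin{equation}\label{tail}
\mu(NP)^\alpha\le CN^{1-\varsigma}\mu(P)^\alpha,\qquad\int_{\rn\setminus P}|y|_P^{1-\frac1\alpha}\,d\mu\le C\mu(2P\setminus P).
\end{equation}

Next, let $v$ be any smooth function on $\rn$ with $D^2v>0$, and let $u$ be its Legendre transform. For $s>0$ we define
\[
S(s)=\{u\le\min u+s\},\qquad P(s)=\{y:\wid_{S(s)}(y)\le s\}.
\]
By convexity, $S(Ns)$ lies in a translate of $NS(s)$. Hence $P(s)\subset P(Ns)\subset NP(s)$. John's lemma gives $|S(s)|\,|P(s)|\approx s^n$. The sets $\Omega_z$ and $A_z$ have the same properties.

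\begin{lemma}\label{lem:caps}
Assume $v(0)=0$ and $Dv(0)=0$. Then $v\le s$ on $P(s)$, and
\[
Dv\big(\tfrac12P(s)\big)\subset S(s),\qquad |S(s)|\le2\,\big|Dv\big(C_nP(s)\big)\big|.
\]
\end{lemma}

\begin{proof}
For $y\in P(s)$, convexity gives $x\cdot y\le\max\{s,u(x)\}$ for all $x$, so $v(y)\le s$. If $y\in\frac12P(s)$ and $x=Dv(y)$, then $u(x)\le x\cdot y\le\frac12\max\{s,u(x)\}$, so $x\in S(s)$. Finally, a convex function $\psi$ on a convex body $E$ satisfies
\begin{equation}\label{grad}
\int_E\wid_E(D\psi)\,dx\le C_n|E|\osc_E\psi,
\end{equation}
as one sees by normalizing $E$ with John's lemma and integrating along coordinate lines. Apply this to $u$ on $S(s)$ and use Chebyshev's inequality.
\end{proof}

For a convex body $E\subset\rn$ and $z>0$ we set
\[
T(E,z)=z\,\big(|E|/\mu(\{\wid_E\le z\})\big)^\alpha .
\]
By \eqref{tail}, $T(E,z)\to+\infty$ as $z\to+\infty$.

\begin{lemma}[Inner barrier]\label{lem:barrier}
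Assume that $\diam E\le z$ and $E\times[z,3z]\subset\hS_0$. Let $p+J$ be the John ellipsoid of $E$, with center $p$. Let $Z\subset\rno$ be the symmetric ellipsoid with horizontal section $J$ and vertical semi-axis $z$. Then, for large $j$, $\Gamma^j_t$ encloses $(p,2z)+cZ$ for $0\le t\le c\,T(E,z)$.
\end{lemma}

\begin{proof}
Write $T=T(E,z)$ and $A=\{\wid_E\le z\}\supset B_1$. Since $h_Z(y,-1)\approx z(1+|y|_A)$, the bounds \eqref{doubling} and \eqref{tail} give
\[
T^{\frac1\alpha}\int_{\sph^n}h_Z^{1-\frac1\alpha}=2T^{\frac1\alpha}\int_{\rn}h_Z(y,-1)^{1-\frac1\alpha}d\mu\le CT^{\frac1\alpha}z^{1-\frac1\alpha}\mu(A)\le C|Z|.
\]
The solution of the Minkowski problem \cite{CY} provides a smooth symmetric body $L$ whose Gauss curvature, as a function of the normal, is given by $K_L^{-1}=K_Z^{-1}+(T/h_Z)^{1/\alpha}$. Thus $dS_L\ge dS_Z$ and $\int h_Z\,dS_L\le C|Z|$.

These two inequalities are preserved by linear maps. After a map which takes $Z$ to the unit ball, all projections of $L$ onto hyperplanes have area at least $\omega_n$, and $\bd L$ has area at most $C$. By John's lemma, $cZ\subset L\subset CZ$. Therefore $K_L^\alpha\le h_Z/T\le Ch_L/T$. If $\rho'=-C\rho^{-n\alpha}/T$, the bodies $(p,2z)+\rho(t)L$ shrink at least as fast as \eqref{flow} requires. They start in the interior of $\hS_0$ if $\rho(0)=c$ is small, and the comparison principle applies.
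\end{proof}

\begin{proposition}\label{prop:unique}
If $(x,z)$ is an interior point of $\hS_0$, then $\{y\in U:v(y,t)\le x\cdot y-z\}$ is compact for every $t$. Moreover, any smooth complete strictly convex solution of \eqref{flow} which converges to $\Sigma_0$ as $t\to0$ coincides with $\Sigma_t$.
\end{proposition}

\begin{proof}
Move $(x,z)$ to the origin. If $y_k$ leaves every compact subset of $U$, then the unit vectors in the directions $(y_k,-1)$ accumulate at a vector orthogonal to some $e\in\cC\setminus\{0\}$. Apply Lemma \ref{lem:barrier} with $e$ as the vertical direction and $E$ a small ball. It shows that $\hS_t$ contains a ball centered at a multiple of $e$. So $v(y_k,t)>0$ along a subsequence, which proves the first claim.

Let $\tilde v$ belong to another solution. By comparison with $\Gamma^j_t$ we have $v\le\tilde v\le v(\cdot,0)$. The function $\tilde v_\e=(1-\e)\,\tilde v(y,(1-\e)^{-1-n\alpha}t)$ also solves \eqref{dual} in $U$. Concavity in $\tau$ gives
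\[
v(y,t)\ge(1-\e)\,v(y,0)+\e\,v(y,\e^{-1-n\alpha}t).
\]
Hence, on a bounded time interval, $v\ge\tilde v_\e$ outside a compact subset of $U$. The same holds at $t=0$, because $v(\cdot,0)\ge0$. Apply the maximum principle to $v^j-\tilde v_\e$, and let $j\to\infty$ and then $\e\to0$.
\end{proof}

From here until the end of section \ref{sec:mono} we assume that $\cC$ is a ray, that is, $\diam\Omega_z=o(z)$. At a given time $t$ we abbreviate
\[
H=H(t),\qquad A=A_H,\qquad d=\diam\Omega_H,\qquad\lambda=H/t .
\]

\begin{proposition}\label{prop:height}
We have $H(t)\to+\infty$, and $\lambda^{1/\alpha}|\Omega_H|\approx\mu(A)$ for large $t$. If $j$ is large depending on $t$, then $\Gamma^j$ satisfies
\begin{equation}\label{speedbd}
w\approx\lambda\qquad\text{on }c_0A\times[t/2,t]
\end{equation}
for some $c_0=c_0(n,\alpha)>0$, and the sets $P(s)$ of $\Gamma^j_t$ satisfy
\begin{equation}\label{PA}
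B_{s/3d}\subset\frac s{3H}\,A\subset P(s)\subset CA\qquad\text{for }0<s\le H.
\end{equation}
\end{proposition}

\begin{proof}
Let $T(z)=T(\Omega_z,z)$. By \eqref{tail}, for large $z$ and $N\ge1$,
\begin{equation}\label{Tgrowth}
cN^\varsigma\, T(z)\le T(Nz)\le N^{1+n\alpha}\,T(z).
\end{equation}
Let $H^j(t)$ be the height of the tip of $\Gamma_t^j$. For $y\in A_z$ we have $|x\cdot y|\le\max\{z,u_0(x)\}$. Hence, whenever $H^j(t)\le z$ and $\e\le1$,
\begin{equation}\label{vH}
|v^j(y,t)+H^j(t)|\le\e z\qquad\text{for }y\in\e A_z .
\end{equation}
Suppose that $H(2t)<z$ and $j$ is large. By \eqref{vH} and \eqref{harnack}, at time $t$ we have $|v|\le2z$ and $w\le6z/t$ on $A_z$. Thus $Dv(\frac12A_z)\subset8(\Omega_z-\Omega_z)$, and \eqref{dual} gives $(t/z)^{1/\alpha}\mu(\frac12A_z)\le C|\Omega_z|$. This says $t\le CT(z)$. It follows that $H(t)\to+\infty$ and that $t\le CT(H(t))$ for large $t$.

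Conversely, Lemma \ref{lem:barrier} gives $H(t)\le2z$ if $t\le cT(z)$. Taking $z=H/3$ we get $t\ge cT(H)$. So $t\approx T(H)$, which is the first assertion.

By \eqref{Tgrowth} there is $N=N(n,\alpha)$ for which Lemma \ref{lem:barrier} applies, with $z=NH$ and $E=\Omega_z$, up to time $2t$. Hence $H(2t)\le H^j(2t)\le2NH$, and $S(2NH)$ contains a translate of $c\,\Omega_H$. The latter gives $P(H)\subset P(2NH)\subset CA$. The other inclusions in \eqref{PA} follow from $S(H)\subset\Omega_{3H}$. Finally, the same bound at time $t/2$ gives $H^j(t/2)\ge H/2N$, while $H^j(0)\to0$. Now \eqref{speedbd} follows from \eqref{harnack} and \eqref{vH}, with $z=2NH$ and $\e$ small.
\end{proof}

\section{Lower bounds on the width near the tip}\label{sec:width}

We show in this section that the sets $P(s)$ shrink geometrically in every direction as $s$ decreases. The first lemma describes the wedge which appears when they do not.

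\begin{lemma}\label{lem:wedge}
Let $v$ be as in Lemma \ref{lem:caps}, let $0<\delta\le\frac12$, and write $P=P(\delta s)$. Suppose that $P\not\subset(1+\delta)^{-1}P(s)$. Then there are $y\in\rn$ and $a_\pm\ge0$, with $a_++a_-=1$, such that for either sign
\[
b=a_\pm+\delta,\qquad\psi(x)=b\,u(x)\mp x\cdot y,\qquad E=\{\psi\le4\delta s\}
\]
satisfy $\psi\ge-2\delta s$, $E\subset S(6s)$, and
\begin{equation}\label{wedge}
|E|\ge\frac b{4n\delta}\,|S(\delta s)|,\qquad\int_E\big(1+|Du|_P\big)\,dx\le\frac{C_n}b\,|E|.
\end{equation}
In particular,
\begin{equation}\label{nondoubling}
|Dv(C_nP)|\ge\frac1{16n\delta}\,|Dv(\tfrac12P)|.
\end{equation}
\end{lemma}

\begin{proof}
Choose $y$ with $1=|y|_{P(s)}\le|y|_P\le1+\delta$. The functions $\xi_\pm(\sigma)=h_{S(\sigma)}(\pm y)$ are nonnegative, nondecreasing and concave. Put $a_\pm=\xi_\pm(s)/s$. By symmetry we treat the sign $+$ and write $a=a_+$.

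Both quotients $\xi_\pm(\sigma)/\sigma$ are nonincreasing, and their sum is at most $1+\delta$ at $\sigma=\delta s$. So $\xi_+(\sigma)/\sigma$ is at most $a+\delta$ for $\sigma\ge\delta s$, and at most $a$ for $\sigma\ge s$. Hence $\xi_+(\sigma)\le a\sigma+2\delta s$ for all $\sigma$. This means $\psi\ge\delta u-2\delta s$, which gives the first two claims.

The set $E$ contains $S(\delta s)$, and $\delta s\le\wid_{S(\delta s)}(y)\le2\delta s$. It also contains the origin and the point of $S(s)$ at which $x\cdot y=as$. So $\wid_E(y)\ge bs/2$. The volume of a convex body lies between $1/n$ times and one times the product of its width and its largest cross section in a given direction. This proves the first inequality in \eqref{wedge}. Next, $Du=(y+D\psi)/b$ and $|D\psi|_P\le\wid_E(D\psi)/\delta s$. So the second inequality follows from \eqref{grad}.

Finally, choose the sign for which $b\ge\frac12$. Then $Du\in C_nP$ on half of $E$, and Lemma \ref{lem:caps} gives \eqref{nondoubling}.
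\end{proof}

We cannot yet exclude \eqref{nondoubling}, since $w$ is bounded below only on the small set $c_0A$. We use instead that one face of the wedge is far from the initial tip, so that it must move.

\begin{theorem}[The tip is not a wedge]\label{thm:width}
There is $\delta=\delta(n,\alpha)>0$ such that, for large $t$ and then large $j$, the hypersurface $\Gamma^j_t$ satisfies $P(\delta s)\subset\frac12P(s)$ for $0<s\le H$. Consequently, for some $\beta=\beta(n,\alpha)>0$,
\begin{equation}\label{decay}
P(\sigma)\subset C\,(\sigma/s)^\beta P(s)\qquad\text{for }0<\sigma\le s\le H.
\end{equation}
\end{theorem}

\begin{proof}
It suffices to prove $P(\delta s)\subset(1+\delta)^{-1}P(s)$ for one small $\delta$, and then to replace $\delta$ by a power of it. Suppose that this inclusion fails. We move the tip of $\Gamma^j_t$ to the origin and use the notation of Lemma \ref{lem:wedge}.

\smallskip\noindent\emph{Case 1: $\delta s\ge3d$.} Here $B_1\subset P$ by \eqref{PA}. The tip of $\Gamma^j_0$ is now a point $(x_0,-h_0)$ with $H/2\le h_0\le2H$ and $x_0\in\Omega_{2H}-\Omega_{2H}$. The two numbers $\pm x_0\cdot y+a_\pm h_0$ add up to $h_0$. We may therefore assume that $x_0\cdot y+a_+h_0\ge H/4$, and we take the sign $+$. On $E$ define
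\[
\ell=x_0\cdot Du+h_0-(x\cdot Du-u),\qquad\rho=1+|Du|_P .
\]
Since $\ell\le v(Du,0)-v(Du,t)$, inequality \eqref{harnack} gives $\ell\le Ctw$. Since $x\cdot Du-u\ge0$ and $P\subset CA$, we also have $\ell\le CH\rho$.

The set $E\subset S(6s)$ is compactly contained in the domain of $u$, and $\psi=4\delta s$ on $\bd E$. Integration by parts gives $\int_ED\psi=0$ and
\[
b\int_E(x\cdot Du-u)=\int_E(x\cdot D\psi-\psi)=\int_E\big(n(4\delta s-\psi)-\psi\big)\le(6n+2)\,\delta s\,|E|.
\]
Thus $Du$ has mean $y/b$ on $E$, and $\int_E\ell\ge H|E|/8b$ if $\delta$ is small. Let $G=\{x\in E:\ell\ge cH\rho\}$. For small $c$, the second inequality in \eqref{wedge} shows that $\int_{E\setminus G}\ell\le H|E|/16b$. Hence $\int_G\rho\ge c|E|/b$. On $G$ we have $w\ge c\lambda\rho$. By \eqref{wedge}, \eqref{dual} and \eqref{tail},
\[
\frac c\delta\,|S(\delta s)|\le\int_G\rho\,dx\le C\lambda^{-\frac1\alpha}\int_{\rn}(1+|y'|_P)^{1-\frac1\alpha}\,d\mu(y')\le C\lambda^{-\frac1\alpha}\mu(P).
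\]
On the other hand $cP\subset c_0A\cap\frac12P$, so Lemma \ref{lem:caps}, \eqref{speedbd} and \eqref{doubling} give $|S(\delta s)|\ge c\lambda^{-1/\alpha}\mu(P)$. This is a contradiction for small $\delta$.

\smallskip\noindent\emph{Case 2: $\delta s<3d$.} Recall that $P(H)\subset CA$ and $d/H\to0$. Iterating Case 1, we get $C_nP\subset c_0A$ for large $t$. Then \eqref{speedbd} and \eqref{doubling} give $|Dv(C_nP)|\le C|Dv(\frac12P)|$, with $C$ independent of $\delta$. This contradicts \eqref{nondoubling} for small $\delta$.
\end{proof}

\section{Speed estimates}\label{sec:speed}

In the next theorem the density $f$ is arbitrary, and the constants do not depend on it.

\begin{theorem}[H\"older estimate for the speed]\label{thm:holder}
Let $v$ be a smooth solution of \eqref{dual} on $\rn\times[-s_0,0]$ with $D^2v>0$, where $f=f(y)$ is any smooth positive function. Let $P(s)$ be the sets associated with $v(\cdot,0)$. Assume that
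\[
\Lambda^{-1}\le w\le\Lambda\ \text{ on }P(s_0)\times[-s_0,0],\qquad P(\delta s)\subset\tfrac12P(s)\ \text{ for }0<s\le s_0 .
\]
Then there are $C$ and $\beta>0$, depending only on $n,\alpha,\Lambda,\delta$, such that
\[
\osc_{P(s)\times[-s,0]}w\le C\,(s/s_0)^\beta\qquad\text{for }0<s\le s_0.
\]
\end{theorem}

\begin{proof}
In this proof the constants depend on $n,\alpha,\Lambda,\delta$. Denote the oscillation by $O(s)$. It is enough to find $N$, $\vartheta$ and $\e$ such that
\begin{equation}\label{oscdecay}
O(\vartheta s/2)\le(1-\e/2)\,O(Ns)\qquad\text{whenever }Ns\le s_0.
\end{equation}
Let $v^{ij}$ be the inverse of $D^2v$, and let $V^{ij}=v^{ij}\det D^2v$ be the cofactor matrix, which is divergence free. Differentiating \eqref{dual} gives
\begin{equation}\label{lin}
w_t=\alpha w\,v^{ij}w_{ij}.
\end{equation}

\noindent\emph{Step 1: Normalization.} We may divide $v$ and $t$ by $s$, change $y$ linearly and subtract a fixed affine function from $v$, since this only changes $f$. So assume that $s=1$, $v(0,0)=0$ and $B_1\subset S(1)\subset\overline B_n$. Then $B_{1/2n}\subset P(1)\subset\overline B_{1/2}$. Since $v$ decreases in time,
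\[
u\le1\ \text{ on }B_1,\qquad v\ge|y|-1\ \text{ on }\rn,\qquad\text{for }-1\le t\le0 .
\]
Lemma \ref{lem:caps} gives $v(y,0)\le\sigma+y\cdot Dv(0,0)$ on $P(\sigma)$, where $Dv(0,0)\in S(1)$. In particular $v(\cdot,0)\le2$ on $P(1)$.

As $2^kP(1)\subset P(\delta^{-k})$, for each $R$ there is $N(R)$ such that, if $N\ge N(R)$, then $B_R\subset P(N)$ and $v\le C(R)$ on $B_R\times[-1,0]$. Let $M=C(16)$, $R_0=2M+18$ and $N=N(R_0+2)$. Then $|Dv|\le C$ on $B_{R_0+1}\times[-1,0]$. The map $y+Dv$ is injective and bounded there, so the integral of $\det(I+D^2v)$ over $B_{R_0+1}$ is bounded. Also $Dv(B_2)\supset B_{1/2}$ at $t=0$. Since $f\approx\det D^2v$, we get
\begin{equation}\label{mass}
\int_{B_{R_0+1}}\operatorname{tr}V\,dy\le C\quad\text{for }-1\le t\le0,\qquad c\le\mu(B_2)\le\mu(B_{R_0+1})\le C.
\end{equation}

\noindent\emph{Step 2: A set on which $w$ is not extremal.} We may assume $O(N)>0$. Let $k$ be either the maximum or the minimum of $w$ on $P(N)\times[-N,0]$, and let $\zeta=2|w-k|/O(N)\in[0,2]$. The two choices of $\zeta$ add up to $2$, and both solve the linear equation \eqref{lin}. Let $\eta_0$ be a cut-off function between $B_2$ and $B_3$. We choose $k$ so that $\int\eta_0\zeta\,d\mu\ge\mu(B_2)$ at $t=0$. By \eqref{dual} and \eqref{mass},
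\[
\Big|\frac d{dt}\int\eta_0\,(w^{-1/\alpha}-k^{-1/\alpha})\,d\mu\Big|=\Big|\int V^{ij}(\eta_0)_{ij}\,(w-k)\,dy\Big|\le C\,O(N).
\]
The integrand on the left has one sign, and its size is comparable to $O(N)\eta_0\zeta$. Hence $\int\eta_0\zeta\,d\mu\ge c$ on an interval $[-\vartheta,0]$, with $c\le\vartheta\le1/\Lambda$. By \eqref{mass} there is $c_*>0$ with
\begin{equation}\label{large}
\mu\big(B_3\cap\{\zeta(\cdot,t)\ge c_*\}\big)\ge c\qquad\text{for }-\vartheta\le t\le0 .
\end{equation}
To prove \eqref{oscdecay} we show that $\zeta>\e$ on $P(1)\times[-\vartheta/2,0]$ if $\e$ is small. Suppose instead that $\zeta(y_0,t_0)\le\e$ at a point of this set.

\smallskip\noindent\emph{Step 3: A set on which $w$ is almost extremal.} On $\overline B_{15}\times[t_0-\vartheta/2,t_0]$ consider
\[
W=\zeta/\e+v+16\,(t_0-t)/\vartheta .
\]
For $p\in B_{1/2}$, the function $W-p\cdot y$ exceeds $6$ on the parabolic boundary, and it is less than $5$ at $(y_0,t_0)$. So for each $h\in[5,6]$ its spatial minimum first reaches $h$ at an interior point. At that point $\zeta\le7\e$, $DW=p$, $D^2W\ge0$ and $W_t\le0$. By \eqref{lin},
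\[
\alpha w\,v^{ij}W_{ij}-W_t=(n\alpha+1)w+16/\vartheta\le C .
\]
Both terms on the left are nonnegative there. The arithmetic-geometric mean inequality gives $|W_t|\det D^2W\le C\det D^2v\le Cf$. The map $(y,t)\mapsto(DW,W-y\cdot DW)$ has Jacobian $|W_t|\det D^2W$, and it maps the contact points onto $B_{1/2}\times[5,6]$. The area formula yields
\begin{equation}\label{small}
\int_{-\vartheta}^0\mu\big(B_{15}\cap\{\zeta(\cdot,t)\le7\e\}\big)\,dt\ge c.
\end{equation}

\noindent\emph{Step 4: A Poincar\'e inequality.} Fix $t\in[-\vartheta,0]$ and a $C^1$ function $Q$. We view $Q$ as a function of $x=Dv(y,t)$, and we set
\[
e=v^{ij}Q_{y_i}Q_{y_j}=D_xQ\cdot(D^2u)^{-1}D_xQ .
\]
Let $x=Dv(y)$ with $y\in B_{15}$, let $p\in B_{1/2}$, and put $x_\sigma=(1-\sigma)x+\sigma p$ for $0<\sigma\le1$. For a unit vector $\xi$, convexity gives
\[
u(x_\sigma+\sigma\xi/2)\le(1-\sigma)u(x)+\sigma,\qquad u(x_\sigma)\ge u(x)+\sigma\,y\cdot(p-x).
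\]
Hence $|Du(x_\sigma)|\le2(1+v(y)-y\cdot p)<R_0$. So the segment stays in $Dv(B_{R_0})$, and by the Cauchy--Schwarz inequality
\[
|Q(x)-Q(p)|^2\le\big(Du(p)-Du(x)\big)\cdot(p-x)\int_0^1e(x_\sigma)\,d\sigma\le C\int_0^1e(x_\sigma)\,d\sigma .
\]
Integrate over $x$ and $p$, and substitute $x_\sigma$ for $x$ when $\sigma\le\frac12$ and for $p$ when $\sigma\ge\frac12$. If $\bar Q$ is the mean of $Q$ over $p\in B_{1/2}$, we obtain
\[
\int_{B_{15}}|Q-\bar Q|^2\,d\mu\le C\int_{Dv(B_{R_0})}e\,dx=C\int_{B_{R_0}}V^{ij}Q_iQ_j\,dy .
\]
If $Q$ vanishes on the set in \eqref{large}, the right side also bounds $c\,\bar Q^2$. Therefore
\begin{equation}\label{poincare}
\int_{B_{15}}Q^2\,d\mu\le C\int_{B_{R_0}}V^{ij}Q_iQ_j\,dy .
\end{equation}

\noindent\emph{Step 5: The logarithmic estimate.} Let $\chi(\sigma)=\sigma-1-\log\sigma$ for $\sigma\le1$ and $\chi(\sigma)=0$ for $\sigma\ge1$. Then $\chi$ is locally $C^{1,1}$ and $\chi''\ge\chi'^2$. So $Q=\chi((\zeta+\e)/c_*)$ satisfies
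\[
Q_t\le\alpha w\,v^{ij}(Q_{ij}-Q_iQ_j)\qquad\text{a.e.}
\]
Since $Q$ and $w$ are functions of $\zeta$, there is a function $\Psi$ of $\zeta$ with $\Psi_t=\alpha^{-1}w^{-1-1/\alpha}Q_t$ and $0\le\Psi\le C\log(1/\e)$. The last inequality becomes $f\Psi_t\le V^{ij}(Q_{ij}-Q_iQ_j)$. With a cut-off function $\eta$ between $B_{R_0}$ and $B_{R_0+1}$,
\[
\frac d{dt}\int\eta^2\Psi\,d\mu\le-\frac12\int\eta^2V^{ij}Q_iQ_j\,dy+2\int V^{ij}\eta_i\eta_j\,dy .
\]
Integrate over $[-\vartheta,0]$ and use \eqref{mass}, \eqref{poincare} and \eqref{small}. For small $\e$ we find
\[
c\,\log^2(1/\e)\le\int_{-\vartheta}^0\int_{B_{15}}Q^2\,d\mu\,dt\le C\log(1/\e),
\]
which is a contradiction.
\end{proof}

By \eqref{PA} and \eqref{decay} we can fix $c_1=c_1(n,\alpha)\le\frac12$ with $P(c_1H)\subset c_0A$. After multiplying time by $\lambda$, we may apply Theorem \ref{thm:holder} to $\Gamma^j$ with $s_0=c_1H$. Decreasing $\beta$ if necessary, we get
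\begin{equation}\label{holder}
\Big|\frac{w(y,t')}{w(0,t)}-1\Big|\le C\Big(\frac sH\Big)^\beta\qquad\text{for }y\in P(s),\quad0\le t-t'\le\frac s\lambda,\quad s\le c_1H .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
By \eqref{PA}, estimate \eqref{holder} holds for $|y|\le s/3d$. Integrate it in $t'$ and let $j\to\infty$. At $y=0$ this shows that the difference quotients of $H$ in $[t-s/\lambda,t]$ oscillate by at most $C\lambda(s/H)^\beta$. So $H$ is $C^1$ for large $t$, and $w^j(0,t)\to H'(t)$. Taking $s=3d|y|$ we obtain (a). Part (b) follows from Proposition \ref{prop:height}.

Now let $\alpha\ge\frac12$. If $\alpha>\frac12$, then $\mu(A)\to\mu(\rn)<\infty$. If $\alpha=\frac12$, then $\gamma=n$. For unit vectors $\theta$ we have $d\,|\theta\cdot e|\le\wid_{\Omega_H}(\theta)\le d$, where $e$ is the direction of a diameter. So polar coordinates give $\mu(A)=|\sph^{n-1}|\log(H/d)+O(1)$. In both cases (c) amounts to
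\begin{equation}\label{exact}
H'(t)^{-1/\alpha}\mu(A)=(1+o(1))\,|\Omega_H|.
\end{equation}
In both cases we also have $\mu(2\e A\setminus\e A)=o(\mu(A))$ for each fixed $\e>0$.

We work on $\Gamma^j_t$, with $t\to+\infty$ and $j$ sufficiently large depending on $t$. Since $\e A\subset P(3\e H)$, Lemma \ref{lem:caps} and \eqref{holder} give
\begin{equation}\label{image}
\begin{gathered}
|Dv(\e A)|=\big(1+O(\e^\beta)+o(1)\big)\,H'(t)^{-1/\alpha}\mu(A),\\
Dv(\e A)\subset\{u\le(1+7\e)H\}\subset\Omega_{(1+7\e)H}.
\end{gathered}
\end{equation}
The last set has volume at most $(1+7\e)^n|\Omega_H|$. Put the centroid of $\Omega_H$ at the origin. To prove \eqref{exact}, it remains to show that $|Du|_A\to0$ uniformly on $(1-2\eta)\Omega_H$ for every small $\eta>0$.

We may assume that $\Gamma_0^j$ encloses $(1-\frac\eta2)\Omega_H\times\{H\}$. Let $x\in\Omega'=(1-\eta)\Omega_H$ lie in the domain of $u$, and let $y=Du(x)$. Since $u(x)\ge H$,
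\[
v(y,0)-v(y,t)\ge(1-\tfrac\eta2)\,h_{\Omega_H}(y)-x\cdot y\ge c\eta H|y|_A .
\]
So $w\ge c\eta\lambda|y|_A$ by \eqref{harnack}. Using \eqref{dual} and \eqref{tail}, we get
\[
\int_{\Omega'\cap\{|Du|_A\ge\e\}}|Du|_A\,dx\le C(\e,\eta)\,\lambda^{-1/\alpha}\mu(2\e A\setminus\e A)=o(|\Omega_H|).
\]
Normalize $\Omega_H$ by a linear map. As $\e$ is arbitrary, the gradient of the Lipschitz function $\min\{u/H,2\}\ge1$, extended by $2$, tends to zero in $L^1(\Omega')$. By \eqref{image} and (b), for each small $\e$ this function is eventually at most $1+7\e$ on a fixed fraction of $\Omega'$. By the usual Poincar\'e inequality it tends to $1$ in $L^1(\Omega')$. Convexity now gives $|Du|_A\to0$ uniformly on $(1-2\eta)\Omega_H$.
\end{proof}

The same estimates turn uniform convergence into smooth convergence.

\begin{proposition}\label{prop:smooth}
Let $v_k$ belong to smooth closed strictly convex solutions of \eqref{flow} for $-1\le t\le0$. Assume that, locally uniformly in $U'\times[-1,0]$ with $U'$ open, $\log w_k$ is bounded and $v_k$ converges to a function which is strictly convex in $y$. Then $v_k$ converges in $C^\infty_{\rm loc}(U'\times(-1,0])$.
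\end{proposition}

\begin{proof}
Let $(y_0,t_0)$ range over a compact set, and let $P(s)$ be associated with $v_k(y_0+\cdot\,,t_0)$. Put $I(y)=v_k(y_0+y,t_0)+v_k(y_0-y,t_0)-2v_k(y_0,t_0)$. Lemma \ref{lem:caps} and the inequality $x\cdot y\le u(x)+v(y)$ give
\[
\tfrac14\{I\le s\}\subset P(s)\subset\{I\le2s\}.
\]
Hence, for a fixed small $s_0$ and large $k$, the set $P(s_0)$ contains a fixed ball and $y_0+C_nP(s_0)$ lies in a fixed compact subset of $U'$. There $\det D^2v_k$ lies between positive constants, so \eqref{nondoubling} fails for small $\delta$ and all $s\le s_0$. Thus Theorem \ref{thm:holder} applies. As $P(s)\supset(s/s_0)P(s_0)$, the functions $w_k$ are locally uniformly H\"older continuous in $(y,t)$.

Caffarelli's estimate now bounds $v_k(\cdot,t)$ in $C^{2,\beta}_{\rm loc}$. Since $v_k$ is Lipschitz in $t$, interpolation shows that $D^2v_k$ is H\"older continuous in $t$ as well. So \eqref{dual} is uniformly parabolic, and the Schauder estimates bound all derivatives.
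\end{proof}

\section{A monotonicity formula}\label{sec:mono}

In this section $\frac1{n+2}<\alpha\le\frac12$, that is, $0<\gamma\le n$. For $m>0$ define $r=r(m)$ and $\Phi(m)$ by
\[
\mu(B_r)=m,\qquad\Phi(m)=n\omega_n\,r^nf(r).
\]
Then $\Phi'(m)=n-\gamma r^2/(1+r^2)$. So $\Phi$ is increasing and, because $\gamma>0$, strictly concave.

Let $v$ be smooth on $\rn$, with $D^2v>0$, $v(0)=0$, $Dv(0)=0$ and $\det D^2v=gf$. Following \cite{CT}, we fix $p\in Dv(\rn)$, write $x=Dv(y)$, and consider
\[
\varphi=(x-p)\cdot y,\qquad D(s)=\{y:\varphi\le s\},\qquad s>0.
\]
Where $\varphi>0$ we put $a=(x-p)\cdot D^2u\,(x-p)/\varphi$ and $b=y\cdot D^2v\,y/\varphi$. Then
\[
ab\ge1,\qquad(x-p)\cdot D_x\varphi=(1+a)\varphi,\qquad y\cdot D_y\varphi=(1+b)\varphi .
\]
Moreover $\varphi\ge v-p\cdot y\to+\infty$ as $|y|\to\infty$. So $D(s)$ is a smooth compact domain which is star-shaped about $0$, and $Dv(D(s))$ is star-shaped about $p$. We write their boundaries as $y=R(\theta,s)\,\theta$ and $x=p+\rho(\xi,s)\,\xi$, with $\theta,\xi\in\sph^{n-1}$. Disintegrate $d\mu=d\pi_s\,ds$ along the level sets of $\varphi$. Since $dx=g\,d\mu$, polar coordinates give
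\begin{equation}\label{polar}
s(1+b)\,d\pi_s=R^nf(R)\,d\theta,\qquad s(1+a)\,g\,d\pi_s=\rho^n\,d\xi .
\end{equation}

Let $G$ be a symmetric convex body or $\rn$. We define
\[
m=m(s)=\mu(D(s)\cap G),\qquad\Theta(s)=\frac{r(m)}s\Big(\frac m{\omega_n}\Big)^{1/n}.
\]
For the rotationally symmetric translator of unit speed, with $p=0$ and $G=\rn$, one has $\Theta\equiv1$. In general, for almost every $s$,
\begin{equation}\label{theta}
m'=\pi_s(G),\qquad\frac{s\,\Theta'}\Theta=s\,m'\Big(\frac1{\Phi(m)}+\frac1{nm}\Big)-1 .
\end{equation}
Jensen's inequality for $\Phi$, applied to the radial function of $D(s)\cap G$, gives
\begin{equation}\label{jensen}
Y:=\int_Gs(1+b)\,d\pi_s\le\Phi(m).
\end{equation}
If $G=\rn$, equality holds only when $D(s)$ is a ball about the origin. Finally, if $p\in S(s)$, then Lemma \ref{lem:caps} and the inequality $u(x)\le u(p)+\varphi$ give
\begin{equation}\label{Dincl}
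\tfrac12P(s)\subset D(s),\qquad Dv(D(s))\subset S(2s).
\end{equation}

\begin{theorem}[Rigidity of translators]\label{thm:rigid}
Let $v$ be an entire convex solution of $\det D^2v=f$ with $v(0)=0$ and $Dv(0)=0$. If $(\diam S(s))^n/|S(s)|$ is bounded for $s\ge1$, then $v$ is rotationally symmetric.
\end{theorem}

\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$. We take $p=0$ and $G=\rn$, write $r(s)$ for $r(m(s))$, and allow the constants to depend on $v$.

\smallskip\noindent\emph{Step 1: Monotonicity.} Let $\bar a$ and $\bar b$ be the means of $a$ and $b$ with respect to $\pi_s$, so that $\bar a\bar b\ge1$. By \eqref{polar}, $sm'(1+\bar a)=nm$ and $sm'(1+\bar b)=Y$. Hence \eqref{theta} and \eqref{jensen} give
\begin{equation}\label{deficit}
\frac{s\,\Theta'}\Theta\le-\Delta,\qquad\Delta:=1-\frac1{1+\bar a}-\frac1{1+\bar b}=\frac{\bar a\bar b-1}{(1+\bar a)(1+\bar b)}\ge0 .
\end{equation}
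Since $\det D^2v(0)=1$, we have $\Theta(0+)=1$. It suffices to find $s_k\to+\infty$ with $\Theta(s_k)\to1$. For then $\Theta\equiv1$ and equality holds in \eqref{jensen}, so $y\cdot Dv$ is radial, and so is $v$.

Let $s\ge1$. By Lemma \ref{lem:caps}, \eqref{doubling} and \eqref{Dincl}, we have $m\approx|S(s)|\approx(\diam S(s))^n$ and $R(\theta,s)\ge s/(2\diam S(s))$. It follows that
\[
c\le\Theta\le1,\qquad r\approx s/\diam S(s),\qquad R\ge cr,\qquad\int_1^\infty\Delta\,\frac{ds}s<\infty .
\]
Also $m(Ns)/m(s)\le(r(Ns)/r(s))^n$ for $N\ge1$, because $f$ is decreasing. Together with $\Theta\approx1$ this gives $r(Ns)\ge c\sqrt N\,r(s)$. In particular $r\to\infty$.

\smallskip\noindent\emph{Step 2: Good scales.} Since $Y=\int_{D(s)}\operatorname{div}(yf)\,dy$ and $m\to\infty$, we have $Y/m\to n-\gamma$. Since $r^nf(r)$ is increasing and $R\ge cr$, we also have $Y\approx r^nf(r)$, and $m\le CY\log s$ for large $s$. Let $\kappa=2-\gamma/n\in[1,2)$. Along any sequence $s\to\infty$ with $\Delta\to0$,
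\[
1+\bar b=\frac{1+Y/nm}{1-\Delta}\to\kappa,\qquad1+\bar a=\frac{nm}Y\,(1+\bar b)\le C\log s .
\]
The means of $a/\bar a+\bar a/a$ and $b/\bar b+\bar b/b$ are at most $1+\bar a\bar b$. So if $\bar a\bar b\to1$, then $a/\bar a$ and $b/\bar b$ tend to $1$ in probability for the normalized measure $\pi_s$. As their means are $1$, they do so in $L^1$ as well. We draw two conclusions.

First, $b\to\kappa-1$ in probability whenever $s\to\infty$ and $\Delta\to0$. Indeed, if $\gamma=n$ then $\bar b\to0$, and if $\gamma<n$ then $\bar a$ is bounded and $\bar a\bar b\to1$. The convergence holds in $L^1$ in both cases. By \eqref{polar} and $R\ge cr$, it also holds in measure with respect to $d\theta$.

Second, since $\int^\infty ds/(s\log s)$ diverges, we can choose $s_k\to\infty$ with $\Delta(s_k)\log s_k\to0$. Then $\bar a\bar b\to1$ at $s_k$. By \eqref{polar}, as measures on $\bd D(s_k)$,
\begin{equation}\label{TV}
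\frac{\rho^n\,d\xi}{nm}-\frac{R^nf(R)\,d\theta}Y\longrightarrow0\qquad\text{in total variation}.
\end{equation}

\noindent\emph{Step 3: The blow-down is homogeneous.} Let $r_k=r(s_k)$ and $v_k(y)=v(r_ky)/s_k$, and let $u_k$ be the Legendre transform of $v_k$. By Lemma \ref{lem:caps} and Step 1, $0\le v_k\le N$ on $B_{c\sqrt N}$ for all $N\ge1$. So a subsequence converges locally uniformly to a convex function $v_\infty$. The sets $\{u_k\le1\}$ have diameter and volume comparable to $1$.

We have $\bd\log R/\bd\log s=1/(1+b)$. Moreover $\Delta\to0$ in $L^1(ds/s)$ on $[s_k/N,Ns_k]$ for each $N$. By the first conclusion of Step 2, along a subsequence,
\[
R(\theta,Ns_k)/R(\theta,s_k)\to N^{1/\kappa}\qquad\text{for a.e. $\theta$ and all }N>0 .
\]
Put $h_k(\theta)=r_k/R(\theta,s_k)\le C$. On these rays the last limit says that $y\cdot Dv_k-(|y|h_k)^\kappa\to0$. Integrating along them, we see that $v_\infty$ is homogeneous of degree $\kappa$. So $v_\infty=h^\kappa/\kappa$, where $h=h_L$ for a compact convex set $L\ni0$. The radial derivative of $v_\infty$ is continuous away from $0$, so by convexity $h_k\to h$ uniformly.

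The Legendre transform $u_\infty$ of $v_\infty$ is $\frac{\kappa-1}\kappa|x|_L^{\kappa/(\kappa-1)}$. When $\kappa=1$ this means $0$ on $L$ and $+\infty$ outside. As $\{u_\infty\le1\}$ has positive volume, $L$ has interior points. The functions $u_k$ converge to $u_\infty$ locally uniformly inside its domain, and to $+\infty$ outside the closure of its domain.

\smallskip\noindent\emph{Step 4: The equation for $L$.} Let $\rho_k=r_k\,\rho(\cdot,s_k)/s_k$ and $x_k=\rho_k(\xi)\xi$. Then $x_k\cdot Du_k(x_k)=1$ and $u_k(x_k)\le1$, so $\rho_k\le C$. If $\xi$ lies outside the closed cone spanned by $L$, then $\rho_k(\xi)\to0$. If the ray through $\xi$ meets the interior of $L$, then convexity along this ray shows that $\rho_k(\xi)$ tends to the radial function $\rho_L(\xi)$. In the latter case $|Du_k(x_k)|\ge c$, and for $x'$ in the interior of $L$,
\[
\limsup\,Du_k(x_k)\cdot(x'-x_k)\le\limsup\,\big(u_k(x')-u_k(x_k)\big)\le0 .
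\]
So the direction $\theta$ of $Du_k(x_k)$ accumulates only at outer normals of $L$ at $\rho_L(\xi)\xi$, and this normal is unique for a.e.\ such $\xi$. By dominated convergence, the image under $\theta$ of the first measure in \eqref{TV} converges weakly to the cone volume measure $h\,dS_L/n|L|$.

The second measure in \eqref{TV} has density at least $c$ with respect to $d\theta$. Along a subsequence, this density converges to a constant multiple of $h^{\gamma-n}$, locally uniformly on $\{h>0\}$. Therefore $h\,dS_L\ge c\,d\theta$, so that $\{h=0\}$ is a null set for $d\theta$, and
\begin{equation}\label{shrinker}
dS_L=c'\,h^{1-\frac1\alpha}\,d\theta\qquad\text{on }\{h>0\},\quad\text{for some }c'>0 .
\end{equation}

\noindent\emph{Step 5: $L$ is the unit ball.} We first show that $h>0$, by the reflection argument of \cite{GN}. Otherwise $\{h=0\}$ is a nontrivial closed convex cone which contains no line. So it contains a unit vector $e$ with $e\cdot\theta\ge0$ on all of it. Let $\theta'$ be the reflection of $\theta$ in $e^\perp$. Since $L\subset\{x\cdot e\le0\}$, we have $h(\theta')\ge h(\theta)$ when $\theta\cdot e>0$, with strict inequality near $e$. This leads to the contradiction
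\[
0=\int\theta\cdot e\;dS_L\ge c'\int_{\{\theta\cdot e>0\}}\theta\cdot e\,\big(h(\theta)^{1-\frac1\alpha}-h(\theta')^{1-\frac1\alpha}\big)\,d\theta>0 .
\]
So \eqref{shrinker} holds on the whole sphere. By Caffarelli's regularity theory and bootstrapping, $\bd L\subset\rn$ is a smooth closed strictly convex hypersurface, on which $K^{\alpha/(1-\alpha)}$ is a constant multiple of $h$. For powers greater than $\frac1{n+1}$, the only such hypersurfaces in $\rn$ are spheres about the origin; see \cite{BCD}, and \cite{A03} for curves. Our power $\frac\alpha{1-\alpha}$ is in this range.

Since $\mu(D(s_k))=\mu(B_{r_k})$, each $h_k$ takes the value $1$. Hence $L=\overline B_1$ and $\rho_k\to1$. It follows that $m(s_k)=(s_k/r_k)^n(\omega_n+o(1))$, that is, $\Theta(s_k)\to1$.
\end{proof}

We return to the flow. We move the tip of $\Gamma_t^j$ to the origin and dilate by $w(0,t)^{1/n\alpha}$, so that $w(0,t)=1$. We call this the \emph{normalized picture}, and we keep the letters $H$, $d$ and $\Omega_H$ for the dilated objects. The set $A$ does not change, and $\lambda\approx1$. By Proposition \ref{prop:height},
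\begin{equation}\label{normalized}
|\Omega_H|\approx\mu(A),\qquad H^n\approx|A|\,\mu(A)\to+\infty .
\end{equation}
This normalization and \eqref{normalized} are valid for every $\alpha>0$.

\begin{theorem}[Eccentricity estimate]\label{thm:ecc}
Assume \eqref{ecc}, and let $t$ and then $j$ be large. In the normalized picture,
\[
B_{c\sqrt s}\subset P(s)\quad\text{and}\quad(\diam S(s))^n\le C\,|S(s)|\qquad\text{for }1\le s\le cH,
\]
where $c$ and $C$ depend only on $n$, $\alpha$ and $\Lambda_0$.
\end{theorem}

\begin{proof}
Let $s_0=c_1H$ and $G=P(s_0)$. Here $g=w^{-1/\alpha}$, so $g\approx1$ on $G$. By \eqref{decay} we can fix $s_1=cH$ with $C_nP(s_1)\subset G$. Let $s\le s_1$ and $p\in S(s)$. Lemma \ref{lem:caps}, \eqref{doubling} and \eqref{Dincl} give
\[
m(s)\approx|S(s)|\approx\mu(P(s)).
\]

\noindent\emph{Step 1: Almost monotonicity.} Put $s'=\sqrt{ss_0}$ and $\e=(s/s_0)^{\beta/2}$. By \eqref{holder}, $|g-1|\le C\e$ on $P(s')$. We show that the rest of $D(s)$ is negligible.

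Let $y\in D(s)\setminus P(s')$ and $x=Dv(y)$. By \eqref{decay}, $\wid_{S(2s)}(y)\ge cs/\e$. For $x'\in S(2s)$ we have $y\cdot(x'-x)\le u(x')-u(x)\le2s$. For $x''$ on the segment $[p,x]$ we have $y\cdot(x-x'')\le s$. So $h_{S(2s)}(y)-y\cdot x''\le3s$. Thus the segment lies in $S(2s)$, but outside the image of $S(2s)$ under the dilation by $1-C\e$ about its centroid. The union of all these segments therefore has volume at most $C\e m$.

It follows that $|Dv(D(s))|\le(1+C\e)m$. It also follows that the integral of $\rho^nd\xi$ over $\bd D(s)\setminus P(s')$ is at most $C\e m$. By \eqref{polar},
\[
Y_*:=\int_Gs(1+a)\,d\pi_s\le(1+C\e)\,nm .
\]
Since $ab\ge1$, we have $1\le\vartheta^2(1+b)+(1-\vartheta)^2(1+a)$ for every $\vartheta\in[0,1]$. Integrating over $G$ and minimizing in $\vartheta$ gives $sm'\,(1/Y+1/Y_*)\le1$. By \eqref{theta} and \eqref{jensen},
\[
s\,\Theta'/\Theta\le C\,(s/s_0)^{\beta/2}.
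\]
The point $p$ belongs to $S(\sigma)$ for all $\sigma\ge s$, so we may integrate from $s$ to $s_1$. This gives $\Theta(s)\ge c\,\Theta(s_1)$.

\smallskip\noindent\emph{Step 2: The largest scale.} By \eqref{Dincl} and \eqref{PA}, the set $D(s_1)\cap G$ contains $B_{cH/d}$. By \eqref{ecc}, $A\subset B_{CH/d}$. So $m(s_1)\ge c\mu(A)\ge cd^n$, by \eqref{normalized} and \eqref{ecc}. Hence $\Theta(s_1)\ge c$, and therefore $\Theta(s)\ge c$ for every choice of $p\in S(s)$.

\smallskip\noindent\emph{Step 3: Conclusion.} Let $1\le s\le s_1$, and let $p$ be the centroid of $S(s)$. For $y\in D(s)$ and $x'\in S(s)$ we have $y\cdot(x'-p)\le u(x')+\varphi\le2s$. So $D(s)\subset P':=2(n+1)P(s)$. Let $r=r(m(s))$. From $rm^{1/n}\ge cs$, $m\le\omega_nr^n$ and $|P'|\approx s^n/m$ we get
\[
r\ge c\sqrt s,\qquad|P'|\le Cr^n,\qquad\mu(B_r)\le\mu(P').
\]
The function $f$ is radially decreasing, and $f(Nr)\le CN^{-\gamma}f(r)$ for $N\ge1$ because $r\ge c$. Hence
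\[
f(r)\,|B_r\setminus P'|\le\mu(B_r\setminus P')\le\mu(P'\setminus B_r)\le f(r)\,\big(|P'\cap B_{Nr}|+CN^{-\gamma}r^n\big).
\]
For a fixed large $N$ this gives $|P'\cap B_{Nr}|\ge cr^n$. So the symmetric body $P'$ contains $B_{cr}$. As $|P'|\le Cr^n$, it is contained in $B_{Cr}$. Thus all widths of $S(s)$ are comparable to $s/r$, and both claims follow.
\end{proof}

\section{Long time behavior}\label{sec:long}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is enough to prove the smooth convergence for $\Gamma^{j_k}_{t_k}$, where $t_k\to+\infty$ and $j_k\ge j(t_k)$ are arbitrary and $j(t)$ is sufficiently large. Indeed, all derivatives of the rescaled Legendre transforms are then bounded on each compact set, uniformly for large $t$ and $j\ge j(t)$, and we may let $j\to\infty$ first. In particular the tip of $\Sigma_t$ is unique for large $t$.

\smallskip\noindent\emph{Step 1: The case} (ii). Let $v_k$ describe $\Gamma^{j_k}$ in the normalized picture, with $t_k$ shifted to $0$. By \eqref{PA}, \eqref{holder} and \eqref{normalized},
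\begin{equation}\label{wone}
w_k\to1\qquad\text{locally uniformly in }\rn\times[-1,0].
\end{equation}
Theorem \ref{thm:ecc} and Lemma \ref{lem:caps} give $0\le v_k(\cdot,0)\le s$ on $B_{c\sqrt s}$, for $1\le s\le cH$. So a subsequence converges locally uniformly to $v_\infty(y)-t$, where $v_\infty$ is an entire convex solution of $\det D^2v_\infty=f$ with minimum $v_\infty(0)=0$. By Proposition \ref{prop:smooth} the convergence is smooth.

The epigraphs of the Legendre transforms converge as well, and so do the sets $S(s)$. By Theorem \ref{thm:ecc}, $v_\infty$ satisfies the hypothesis of Theorem \ref{thm:rigid}. So it is the radial solution, which is determined by $\omega_nv_\infty'(r)^n=\mu(B_r)$. As the limit is unique, the whole family converges.

\smallskip\noindent\emph{Step 2: The case} (iii). We use the normalized picture again, and \eqref{wone} still holds. By Theorem \ref{thm:speed}(c), $|\Omega_H|\to\mu(\rn)$. Together with \eqref{ecc} this gives the precompactness. The tip lies over $\Omega_{(1+o(1))H}$. So along a subsequence of the given $t_k$, the bodies $\Omega_H$ converge to a translate of $\Omega$, which we also call $\Omega$.

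By \eqref{image}, the gradients $Dv_k(\cdot,0)$ map each compact set into arbitrarily small neighborhoods of $\Omega$. Hence a subsequence of $v_k$ converges to $v_\infty-t$, smoothly by Proposition \ref{prop:smooth}, where
\[
\det D^2v_\infty=f,\qquad Dv_\infty(\rn)\subset\Omega,\qquad|\Omega|=\mu(\rn).
\]
Thus $Dv_\infty$ pushes $\mu$ forward to Lebesgue measure on $\Omega$. Only one gradient of a convex function does so \cite{Mc}, and the Legendre transform of $v_\infty$ is the translator over $\Omega$. Its position is fixed by the condition that the tip is the origin. So the whole sequence converges.

\smallskip\noindent\emph{Step 3: The case} (i). Let $v_\cC$ belong to the solution which starts from $\bd\cC$. By scaling, $v_\cC(y,t)=\tau\,v_\cC(y,1)\le0$ on the bounded set $U$, so this solution is a self-expander. Proposition \ref{prop:unique}, applied to interior points of $\cC$ close to the origin, shows that $v_\cC(\cdot,1)\to0$ at $\bd U$.

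The solution starting from $N^{-1}\Sigma_0$ is described by $v_N(y,t)=N^{-1}v(y,N^{1+n\alpha}t)$. Since $\cC\subset\hS_0$,
\[
v_\cC\le v_N\le N^{-1}v(\cdot,0).
\]
Given $\e>0$, choose any open $U'\Subset U$ so large that $v_\cC\ge-\e$ on $\bd U'\times[0,2]$. For large $N$ we have $v_N\le v_\cC+2\e$ on the parabolic boundary of $U'\times[0,2]$. The maximum principle, applied to the closed approximations, gives the same inequality inside. Hence $v_N\to v_\cC$ locally uniformly in $U\times[0,2]$.

By concavity in $\tau$, the speeds of the closed approximations converge to $-\bd_tv_\cC$, locally uniformly for $0<t<2$. If $v_\cC(\cdot,1)$ vanished at a point of $U$, it would vanish identically, and by \eqref{dual} the Monge--Amp\`ere measures of the approximations would not be locally bounded. So $v_\cC(\cdot,1)<0$ in $U$, and its determinant lies locally between positive constants. A contact set with more than one point would have all its extreme points on $\bd U$, and $v_\cC(\cdot,1)$ would vanish on it. Therefore $v_\cC(\cdot,1)$ is strictly convex. Proposition \ref{prop:smooth}, applied on the time interval $[\frac12,1]$, completes the proof.
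\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In both cases $\cC$ is a ray and \eqref{ecc} holds. By Theorem \ref{thm:main}(ii), it suffices to show that $H'(t)$ has a positive finite limit which depends only on $\bar u$.

If $\alpha=\frac12$, then $|\Omega_z|=(1+o(1))\,|\{\bar u\le1\}|\log z$. Theorem \ref{thm:speed}(c) gives $H'(t)^2\to|\sph^{n-1}|/|\{\bar u\le1\}|$.

Let $\alpha<\frac12$, and assume first that $u_0=\bar u$. With $\kappa=2-\gamma/n$ we have $q=\kappa/(\kappa-1)$. For $N\ge1$ the map $(x,z,t)\mapsto(N^{1-\kappa}x,N^{-\kappa}z,N^{-\kappa}t)$ preserves $\hS_0$. It turns $v^j$ into $N^{-\kappa}v^j(Ny,N^\kappa t)$, which solves \eqref{dual} with $f$ replaced by
\[
N^\gamma f(Ny)=(N^{-2}+|y|^2)^{-\gamma/2}\ge f(y).
\]
The upper half of $\Gamma^j_t$ behaves in the same way, by symmetry. So the image of $\Gamma_t^j$ moves inward with speed at least $K^\alpha$, and it stays in $\hS_t$. Hence $N^{-\kappa}H(N^\kappa t)\ge H(t)$, that is, $H(t)/t$ is nondecreasing. Since $|\Omega_z|$ and $\mu(A_z)$ are both comparable to $z^{n/q}$, Theorem \ref{thm:speed}(b) shows that its limit $\lambda(\bar u)$ is positive and finite.

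The graph of $(1\pm\e)\bar u$ is a dilation of the graph of $\bar u$, so $\lambda((1\pm\e)\bar u)\to\lambda(\bar u)$ as $\e\to0$. For general $u_0$ we have $(1-\e)\bar u-C_\e\le u_0\le(1+\e)\bar u+C_\e$, and comparison gives $H(t)/t\to\lambda(\bar u)$. Since $H$ is convex in $\tau$, it follows that $H'(t)\to\lambda(\bar u)$.
\end{proof}

\end{document}
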